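\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem}
\newcommand{\bp}{\mathbb P}
\newcommand{\bq}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\mult}{mult}

\title{Finiteness results for unpolarized Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
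We prove that Calabi--Yau threefolds with $h^{2,1}\ge130$, or with
$h^{1,1}+h^{2,1}>300$, form a bounded family up to flops. In this range a
period point therefore comes from only finitely many birational classes of
threefolds, with no assumption on the degree of a polarization.
\end{abstract}

\section*{Introduction}

Let $\mathcal C_b$ be the set of isomorphism classes of Calabi--Yau threefolds
with $h^{2,1}=b$. The polarized Hodge structure on
$H^3(X,\mathbb Z)/\mathrm{torsion}$ defines the period map
$\phi:\mathcal C_b\to\mathcal D/\Gamma$. Szendr\H oi
\cite[Theorem 4.2]{Sz} proved that, for fixed $\kappa$, only finitely many
polarized threefolds $(X,L)$ with $L^3\le\kappa$ have a given period point.
The period point does not involve $L$, so one would like to remove $\kappa$.

This can be done for any class of threefolds known to be bounded. Fibred
Calabi--Yau threefolds are bounded by work of Engel, Filipazzi, Greer, Mauri
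and Svaldi \cite{EFGMS}, which goes back to Gross \cite{Gr94}. Boundedness
with fixed cubic form and second Chern class is treated in \cite{Wi,BCY}.
Xu \cite{Xu} has recently bounded the Hodge numbers of all Calabi--Yau
threefolds. None of these results bounds the degree of a threefold of Picard
number one with given Hodge numbers, or with given period point. For K3
surfaces, of course, the Hodge numbers are fixed and the degree is unbounded.

Say that the Hodge numbers of $X$ are \emph{large} if
\[
h^{2,1}\ge130\qquad\text{or}\qquad 3h^{1,1}\ge 2h^{2,1}+258 .
\]
This holds whenever $h^{1,1}+h^{2,1}>300$, and whenever the Euler number lies
outside $[-256,170]$. Examples without fibrations include the hypersurfaces
$X_8\subset\bp(1^4,4)$ and $X_{10}\subset\bp(1^3,2,5)$, whose Hodge numbers
are $(1,149)$ and $(1,145)$.

\begin{mainthm}
There is a constant $\kappa_0$ such that every Calabi--Yau threefold with
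large Hodge numbers has a minimal model carrying an ample divisor $L$ with
$L^3\le\kappa_0$. In particular, for $b\ge130$ every fibre of
$\phi:\mathcal C_b\to\mathcal D/\Gamma$ consists of finitely many birational
classes.
\end{mainthm}

We prove this for each fixed Picard number. Xu's theorem is used only to make
$\kappa_0$ independent of that number. The result falls short of the full
statement, that all fibres of $\phi$ are finite, in two ways. It omits the
finitely many Hodge pairs which are not large, among them that of the quintic.
Also, for Picard number greater than one it counts birational classes rather
than isomorphism classes.

In Section 1 we attach to a big class a number, its systole, which is large
when all integral pseudoeffective classes are long. Section 2 shows that a
non-fibred threefold with bounded systoles has a big divisor of bounded volume.
Section 3 contains the main idea: when the systole is large, a twist of the
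tangent or cotangent bundle which is pseudoeffective is almost nef away from
finitely many curves. Sections 4 and 5 turn this into bounds for the Hodge
numbers, and Section 6 draws the conclusions.

Several ideas are borrowed. Section 2 imitates the argument of Kazhdan and
Margulis \cite{KM}. The model for Section 3 is the study of twisted cotangent
bundles of very general hyperk\"ahler manifolds by Anella and H\"oring
\cite{AH}. Chern number inequalities were derived from twisted cotangent and
jet bundles of very ample polarizations in \cite{KW,Kan}, and singular points
were used to produce symmetric differentials in \cite{BO}. Counting jets along
the diagonal is a theme of the recent work surveyed in \cite{Jet}.

\medskip
\noindent{\bf Conventions.}
A Calabi--Yau threefold $X$ is a smooth complex projective threefold with
$K_X\sim0$ and $H^1(\cO_X)=H^2(\cO_X)=0$. We write $\rho=h^{1,1}$, $b=h^{2,1}$
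and $e=c_3(X)=2(\rho-b)$. For real divisor classes, $A\le B$ means that $B-A$
is pseudoeffective. Projective bundles parametrize quotients,
$\cE\langle B\rangle$ denotes a formal twist, and pullbacks of classes are
often left implicit. The \emph{slopes} of a bundle are its Harder--Narasimhan
slopes. We use \cite{Laz} for volumes, Seshadri constants and multiplier ideals.

\section{The systole of a big class}

We recall three groups of facts.

\smallskip
(A) (\cite{Ka88,Ka97,Ko,KMM}.) The minimal models of $X$ are smooth
Calabi--Yau threefolds related by flops. They have the same Hodge numbers,
fundamental group and period point. Strict transform identifies their
N\'eron--Severi lattices, pseudoeffective cones and volume functions. Inside
the big cone, the nef cone is locally rational polyhedral and its faces
correspond to birational contractions.

A big class $\gamma$ has a Zariski decomposition $\gamma=P+N$. Here $P$ is nef
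on some minimal model, $P^3=\vol\gamma$ on that model, and $N$ is effective
with all components contracted by $P$. A nef class which is $\le\gamma$ is
also $\le P$.

Every movable divisor is semiample on some minimal model. Call $X$
\emph{fibred} if some minimal model has a surjective morphism to a curve or a
surface. If $X$ is not fibred, every nonzero movable integral divisor thus has
volume at least $1$.

\smallskip
(B) (Campana--P\u aun \cite{CP}.) Every torsion-free quotient of
$\Omega_X^{\otimes m}$ has pseudoeffective determinant. Since
$T_X=\Omega_X^2$, it follows that $-c_1(\cI)$ is pseudoeffective for every
subsheaf $\cI$ of a tensor power of $\Omega_X$ or $T_X$. Moreover $c_2(X)$ is
non-negative on nef classes \cite{Mi}.

\smallskip
(C) (\cite{Be}.) If $\pi_1(X)$ is infinite, then $X$ is covered by an abelian
threefold or by the product of a K3 surface and an elliptic curve, so
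$\rho=b\le21$. Otherwise the holonomy is $SU(3)$, so all symmetric powers of
$\Omega_X$ and $T_X$ are stable. As we are interested in large Hodge numbers,
\emph{we assume in Sections 3--5 that $\pi_1(X)$ is finite.}

\smallskip
For a big class $\alpha$ and a pseudoeffective class $A$ put
$|A|_\alpha=\min\{s: A\le s\alpha\}$. The \emph{systole} of $\alpha$ is
\[
\sys(\alpha)=(\vol\alpha)^{1/3}\,
\min\{\,|A|_\alpha : A\not\equiv0 \text{ integral and pseudoeffective}\,\}.
\]
Only finitely many such $A$ satisfy a given bound on $|A|_\alpha$, so the
minimum exists and is positive. The systole depends only on the ray of
$\alpha$. For classes of volume one,
\begin{equation}\label{compare}
\alpha'\le c\,\alpha\quad\Longrightarrow\quad\sys(\alpha')\ge\sys(\alpha)/c .
\end{equation}
In particular $\sys$ is continuous.

Call $\alpha$ \emph{normalized} if it is nef, spans a rational ray and has
$\alpha^3=1$. Passing from $\gamma$ to its positive part does not decrease the
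systole. Hence if some big class has systole greater than $M$, so does a
normalized ample class on some minimal model.

\section{Threefolds with bounded systoles}

Throughout this section $X$ is not fibred. Statements similar to the first
lemma are known in all dimensions, cf.\ \cite[\S3]{Ind}; we include a proof.

\begin{lemma}\label{sesh}
A normalized class $\alpha$ has Seshadri constant at least $\epsilon=1/100$ at
a very general point.
\end{lemma}

\begin{proof}
By continuity we may take $\alpha$ ample. Call a curve $C$ \emph{small at} $x$
if $\alpha\cdot C<\epsilon\mult_xC$, and suppose that such curves exist at very
general points. The differentiation lemma (\cite[2.3]{EKL}, \cite[1.3]{Na})
says that if $x$ is very general, $C$ is small at $x$, and $D\equiv\alpha$ is
effective, then
\begin{equation}\label{diff}
\mult_CD\ge\mult_xD-\epsilon .
\end{equation}
Fix such $x$ and $C$. If a section of $m\alpha$ vanishes to order $j$ at $x$,
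its initial form has multiplicity at least $j-\epsilon m$ at a fixed tangent
direction of $C$. These forms span a space of dimension at most
$(\epsilon m+1)(j+1)$. Summing over $j\le5m$ gives $m^3/8+O(m^2)$, which is
less than $h^0(m\alpha)\sim m^3/6$. So there is an effective $D\equiv\alpha$
with $\mult_xD>5$.

There are only countably many rigid prime divisors. A prime divisor through a
very general point is therefore movable and has volume at least $1$, so its
coefficient in $D$ is at most $1$. Let $y$ be a very general point of $C$; it
is also very general in $X$. Then $C$ is the only component of
$\{\mult D\ge4\}$ through $y$. By \eqref{diff}, applied at $x$ and then at $y$,
every curve small at $y$ lies in this locus. Hence $\alpha\cdot C<\epsilon$,
and $C$ is the only curve of degree less than $\epsilon$ through $y$. It
follows that $C$ is a general fibre of a rational map from $X$ to a surface.

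The log canonical threshold $c$ of $D$ at the generic point of $C$ is at most
$1/2$, and $C$ is a log canonical centre of $(X,cD)$. Subadjunction
\cite[Theorem 1.1]{FH} gives $2g-2\le c\,\alpha\cdot C<2$ for the geometric
genus $g$ of $C$. Resolve the rational map by $X'\to X$. Then $K_{X'}$ has
degree $2g-2\le0$ on a general fibre, so this fibre misses the exceptional
locus. An ample divisor on the surface now yields a nonzero movable divisor on
$X$ of degree zero on a covering family of curves. Such a divisor is not big,
contrary to (A).
\end{proof}

\begin{lemma}\label{contracted}
There is an absolute constant $C_0$ with the following property. If $P$ is
nef, $P^3=1$, and $P$ contracts a prime divisor $E$, then $E\le C_0P$.
\end{lemma}

\begin{proof}
Approximating within a face of the nef cone, we may take $P$ normalized. Run
the $E$-minimal model program over the target of the contraction. After
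finitely many flops, $E$ is the exceptional divisor of an extremal contraction
$g$, and $P$ is a pullback by $g$.

If $g(E)$ is a point, then $E$ is a generalized del Pezzo surface with
$E^3\le9$ \cite[\S5]{Gr97}. Restricting successively to $E$ gives
$\vol(P-tE)\ge1-9t^3$, so $E\le3P$.

Suppose that $g(E)$ is a curve. Over a general point of it, $X$ is
analytically the product of a disc and the minimal resolution of a Du Val
point \cite{Re}. A $(-2)$-curve has a neighbourhood isomorphic to one of the
zero section of $\cO_{\bp^1}(-2)$. So at a general point of $E$ there are
coordinates $w,y,z$ with $E=\{w=0\}$ in which all sections of $mP$ are power
series in $z,w,wy,wy^2$. The operator $\partial_w^a\partial_y^i\partial_z^l$
takes such a series to one vanishing on $E$ to order at least $i/2-a$.

By Lemma \ref{sesh}, a large integral multiple $mP$ separates jets of order
$n=\lfloor m/200\rfloor$ at a general point. Choose $r=\binom{n+3}3$ sections
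whose jets there form a basis. Their Wronskian is a nonzero section of the
determinant of the jet bundle, which is $rmP$ because $K_X\sim0$. It vanishes
on $E$ to order at least
\[
\sum_{a+i+l\le n}\max(0,\,i/2-a)\ \ge\ c\,n^4
\]
for an absolute $c>0$. Since $rm/n^4$ is bounded, the lemma follows.
\end{proof}

\begin{propos}\label{KM}
If $\sys\le M$ on the big cone of $X$, then $X$ has a big integral divisor
whose volume is bounded in terms of $M$ and $\rho$.
\end{propos}

\begin{proof}
Let $\sigma\le M$ be the supremum of $\sys$. After changing the model, choose
a normalized ample $\alpha$ with $\sys(\alpha)>\sigma/2$. Put
\[
\delta=1/(25\rho^3),\qquad M'=\max(2C_0,3M)/\delta .
\]
Let $\cA$ be the finite nonempty set of nonzero integral pseudoeffective
classes with $|A|_\alpha\le M'$. If the cone spanned by $\cA$ contains a big
class, then by Carath\'eodory's theorem a sum of at most $\rho$ elements of
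$\cA$ is big. Its volume is at most $(\rho M')^3$, as required. We assume that
this cone contains no big class and derive a contradiction.

Let $G$ be the convex hull of the classes $A/|A|_\alpha$, $A\in\cA$. Choose
$t$ maximal such that $\beta=\alpha-tg$ is pseudoeffective for some $g\in G$.
As $G$ lies in a hyperplane, $g$ is a convex combination of at most $\rho$
generators. One of them has weight at least $1/\rho$, whence $t\le\rho$. The
convex set $\alpha-tG$ misses the big cone. Separating the two, we find a
linear form $\ell$, non-negative on pseudoeffective classes, with
\[
\ell(\alpha)=1,\qquad\ell(\beta)=0,\qquad
\ell(A)\ge|A|_\alpha/\rho\quad(A\in\cA).
\]
Put $\gamma=\beta+\delta\alpha$ and $v=(\vol\gamma)^{1/3}$. Then
$\delta\alpha\le\gamma\le2\alpha$ and $v\ge\delta$. For nonzero integral
pseudoeffective $A$ we have
\[
v|A|_\gamma\ge\frac{\delta M'}2>\sigma\quad(A\notin\cA),\qquad
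v|A|_\gamma\ge v\,\frac{\ell(A)}{\ell(\gamma)}
>\frac v{\rho\delta}\cdot\frac\sigma2\quad(A\in\cA).
\]
Since $\sys(\gamma)\le\sigma$, we must have $v<2\rho\delta$.

Write $\gamma=P+N$ as in (A), so that $\delta\alpha\le P$. By Lemma
\ref{contracted}, each component $E$ of $N$ satisfies
$E\le C_0P/v\le(2C_0/\delta)\alpha$, and so lies in $\cA$. Pull back $P$ and
$\alpha$, from the models on which they are nef, to classes $p$ and $a$ on a
common resolution. Then $\delta a\le p$ by the negativity lemma, so
\[
p\cdot a^2\le p^3/\delta^2<8\rho^3\delta<1/3 .
\]
By Siu's inequality \cite[2.2.15]{Laz}, $a-p$ is big. Hence
$tg+N=(1+\delta)\alpha-P$ is big. This class lies in the cone spanned by
$\cA$, a contradiction.
\end{proof}

\section{Twisted tangent and cotangent bundles}

Let $\alpha$ be a normalized class and let $\cE$ be $\Omega_X$ or $T_X$. Write
$\pi:\bp(\cE)\to X$ for the projection and $\xi=c_1(\cO(1))$, so that
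$K_{\bp(\cE)}=-3\xi$.

\begin{propos}\label{mult}
Let $D\equiv\xi+s\alpha$ be an effective $\bq$-divisor on $\bp(\cE)$, with
$s>0$, and let $k$ be a positive integer with $\sys(\alpha)>k\binom{k+2}2s$.
Then there is an open set $U\subset X$, with complement of dimension at most
one, such that $D$ has multiplicity less than $5/k$ at every point of
$\pi^{-1}(U)$.
\end{propos}

\begin{proof}
Let $\cJ(kD)$ be the multiplier ideal and put
\[
\cI=\pi_*\bigl(\cO(k)\otimes\cJ(kD)\bigr)\subset\Sym^k\cE,\qquad
A=-c_1(\cI).
\]
On a general fibre, $\cO(k)\otimes\cJ(kD)$ is globally generated, by Nadel
vanishing and Castelnuovo--Mumford regularity. So $\cI$ has rank $r>0$. By
(B), $A$ is pseudoeffective. We claim that
\begin{equation}\label{short}
A\le rks\,\alpha .
\end{equation}

We use positivity of direct images (\cite{PT}, \cite[Theorem 21.1]{HPS}) in the
following form. Let $h:Z\to Y$ be a smooth morphism of projective manifolds,
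and let $L\sim_\bq\Delta-h^*B$ be a line bundle, where $\Delta\ge0$ and $B$
are $\bq$-divisors. If $\cV=h_*(K_{Z/Y}\otimes L\otimes\cJ(\Delta))$ has rank
$r$, then $c_1(\cV)+rB$ is pseudoeffective. Indeed, the cited theorem says that
the $L^2$ metric on $\cV$ is semipositive when $B=0$. It is local on $Y$, so
for general $B$ it applies after inserting a local potential of a smooth form
representing $B$. One then takes determinants.

Let $q:Y=\bp(\Sym^6\cE^*)\to X$ parametrize sextic curves in the fibres of
$\pi$, with tautological class $\eta$. On $Z=\bp(\cE)\times_XY$ the universal
sextic $\Sigma$ has class $6\xi+\eta$. Take
\[
\Delta=kD+\tfrac12\Sigma,\qquad L=\cO(k+3),\qquad B=ks\alpha+\tfrac12\eta .
\]
Both $Z$ and $\Sigma$ are smooth over $\bp(\cE)$, so $\cJ(\Delta)$ is the
pullback of $\cJ(kD)$, and $\cV=q^*\cI$ by flat base change. Thus
$rks\alpha-A+\frac r2\eta$ is pseudoeffective on $Y$. Add a small rational
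multiple $\delta$ of an ample class $\eta+H_0$, with $H_0$ a divisor on $X$.
We obtain a nonzero section of $\Sym^m(\Sym^6\cE^*)\otimes\cO_X(G)$, where $G$
is a positive multiple of $rks\alpha-A+\delta H_0$. By (B), $G$ is
pseudoeffective. Letting $\delta\to0$ proves \eqref{short}.

The class $A$ is integral and $|A|_\alpha<\sys(\alpha)$, so $A\equiv0$. As
$\Sym^k\cE$ is stable, $\cI=\Sym^k\cE$ on an open set $U$ whose complement has
codimension at least two. Hence $\cJ(kD)$ is trivial over $U$. On a smooth
fivefold this forces $kD$ to have multiplicity less than $5$
\cite[9.3.2]{Laz}.
\end{proof}

\begin{lemma}\label{leading}
Let $D$ be an effective $\bq$-divisor on a projective manifold $Z$, and let
$\nu:R\to Z$ be a morphism from a smooth projective curve. Suppose that $D$
has multiplicity at most $\mu$ at some point of $\nu(R)$, and that the slopes
of $\nu^*\Omega_Z$ are at most $\tau$, where $\tau\ge0$. Then
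$D\cdot R\ge-\mu\tau$.
\end{lemma}

\begin{proof}
Take $mD$ integral, and let $j\le m\mu$ be its multiplicity at a general point
of $\nu(R)$. The $j$-jet of its equation is a nonzero section of
$\nu^*(\Sym^j\Omega_Z\otimes\cO(mD))$. So $j\tau+mD\cdot R\ge0$.
\end{proof}

\begin{propos}\label{nef}
In the situation of Proposition \ref{mult}, suppose that $k>15$ and put
$s'=s/(1-15/k)$. If $\nu:R\to X$ is a curve meeting $U$, then the slopes of
$\nu^*\cE$ lie between $-s'\alpha\cdot R$ and $2s'\alpha\cdot R$.
\end{propos}

\begin{proof}
Let $-m\le0$ be the least slope. Since $\nu^*\cE$ has rank three and degree
zero, all slopes of $\nu^*\Omega_X$ and $\nu^*T_X$ are at most $2m$. The number
$-m$ is the infimum of the degrees of quotient line bundles of $\nu^*\cE$ on
finite covers of $R$, all degrees being divided by the degree of the cover
\cite{Mi}. A quotient of degree $d\ge-m$ defines a curve in $\bp(\cE)$ on which
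$\xi$ has degree $d$. Because $\Omega_{\bp(\cE)/X}\subset\pi^*\cE(-1)$, the
slopes of $\Omega_{\bp(\cE)}$ on this curve are at most $3m$. Lemma
\ref{leading} gives $d+s\alpha\cdot R\ge-15m/k$. Letting $d\to-m$ we get
$m\le s'\alpha\cdot R$.
\end{proof}

\section{Chern number inequalities}

We first estimate the contribution of flopping curves.

\begin{lemma}\label{local}
Let $f:X\to\bar X$ be a small contraction with $n$ exceptional curves. Put
$d_\Omega=2$ and $d_T=1$. Then $R^1f_*\Sym^j\cE$ has length at least
$d_\cE\,n\,j^5/120-O(j^4)$.
\end{lemma}

\begin{proof}
An exceptional curve $R$ is smooth and rational, and its normal bundle
$\mathcal N$ has degree $-2$. Let
$0\to\mathcal K\to\cE|_R\to\mathcal M\to0$ be the conormal sequence if
$\cE=\Omega_X$, and the normal sequence if $\cE=T_X$. Let $\cQ_R$ be the
quotient of $\Sym^j\cE=\pi_*\cO(j)$ by the sections vanishing to order at least
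$\theta j$ along $\bp(\mathcal M)\subset\bp(\cE)$, where $0<\theta\le1$. In an
adapted local frame one sees that $\cQ_R$ has a filtration with quotients
\[
\Sym^a\mathcal N^*\otimes\Sym^c\mathcal K\otimes\Sym^{j-c}\mathcal M,
\qquad a+c<\theta j .
\]
Take $\theta=1$ for $\Omega_X$ and $\theta=2/3$ for $T_X$. By Riemann--Roch on
$R$, the leading coefficient of $\chi(\cQ_R)$, that of $j^5$, is respectively
\[
\iint_{a+c<1}ac\,(a+3c-2)=-\frac2{120},\qquad
\iint_{a+c<2/3}a(1-c)(a+3c-1)=-\frac{256}{243}\cdot\frac1{120},
\]
the integrals being over $a,c\ge0$. The image $\cQ$ of $\Sym^j\cE$ in
$\bigoplus_R\cQ_R$ has finite colength, so $\chi(\cQ)\le\sum\chi(\cQ_R)$. Since
$R^2f_*=0$, the sheaf $R^1f_*\Sym^j\cE$ surjects onto $R^1f_*\cQ$, whose length
is $h^1(\cQ)\ge-\chi(\cQ)$.
\end{proof}

For a normalized class $\alpha$ put $u=c_2(X)\cdot\alpha$, and let $s_\cE$ be
the least $s$ for which $\xi+s\alpha$ is pseudoeffective on $\bp(\cE)$. Both
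numbers are non-negative by (B).

\begin{propos}\label{chern}
For every $\delta>0$ there is a constant $M_0(\delta)$, independent of $X$,
with the following property. Let $\alpha$ be normalized with
$\sys(\alpha)\ge M_0$. Then $\alpha$ contracts only finitely many curves, say
$n$, and
\begin{enumerate}
\item[(i)] $u\le6\,(64/5)^{2/3}+\delta$;
\item[(ii)] $c_3(\cE)+d_\cE\,n\le5us_\cE-10s_\cE^3+\delta$ for
$\cE=\Omega_X$ and $\cE=T_X$.
\end{enumerate}
\end{propos}

Note that $6\,(64/5)^{2/3}<33$, and that $5us-10s^3\le20(u/6)^{3/2}$ for
$s\ge0$. At $u=6\,(64/5)^{2/3}$ the last expression equals $256$. So for small
$\delta$ the two cases of (ii), together with (i), give
\begin{equation}\label{256}
-e+2n\le256,\qquad e+n\le256 .
\end{equation}

\begin{proof}
Let $f:X\to\bar X$ be the contraction defined by $\alpha$, and let
$H=\lambda\alpha$ be the pullback of a sufficiently ample divisor. Take a
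general $S\in|H|$ and let $C$ be its intersection with another general member.
By (B) and the restriction theorem \cite{Fl} on $\bar X$, the bundle $\cE|_C$
is semistable. Hence $h^0(C,\Sym^j\cE(iH))$ is zero for $i<0$ and at most
$\binom{j+2}2(iH^3+1)$ for $i\ge0$. Restricting successively from $S$ to $C$,
and from $X$ to $S$, we get
\begin{align}
h^0(S,\Sym^j\cE(iH))&\le\lambda^3i^2j^2/4+O((i+j+1)^3),\label{crude}\\
h^0(X,\Sym^j\cE(lH))&\le\sum_{js_\cE/\lambda\,\le\, i\,\le\, l}
h^0(S,\Sym^j\cE(iH)).\label{sum}
\end{align}
If $\alpha|_S$ is ample and $\cE|_S\langle s'\alpha\rangle$ is nef, we can do
better in the range $\lambda(i-1)>s'(j+3)$. There the higher cohomology on $S$
vanishes, by Kodaira's theorem on $\bp(\cE|_S)$, and so
\begin{equation}\label{sharp}
h^0(S,\Sym^j\cE(iH))=\lambda^3i^2j^2/4-\lambda uj^4/24+O((i+j+1)^3).
\end{equation}
Here and below we use $\xi^2\alpha^3=1$, $\xi^3\alpha^2=0$, $\xi^4\alpha=-u$
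and $\xi^5=c_3(\cE)$.

\smallskip
\emph{Step 1: proof of (i).} Filtering sections on $X\times X$ by their order
of vanishing on the diagonal gives
\begin{equation}\label{diag}
h^0(X,lH)^2\le\sum_{j\ge0}h^0(X,\Sym^j\Omega_X(2lH)).
\end{equation}
Suppose that $s_\Omega>0$. Insert \eqref{sum} and \eqref{crude}, divide by
$(\lambda l)^6$, and let $l\to\infty$. In the variables $x=i/l$ and
$t=j/(\lambda l)$ this reads
\[
\frac1{36}\le\int_0^2\!\int_0^{x/s_\Omega}\frac{x^2t^2}4\,dt\,dx .
\]
Thus $s_\Omega^3\le32$ in all cases.

Fix a large integer $k$ and take $M_0>11k\binom{k+2}2$. Choose
$s\in(s_\Omega,s_\Omega+1/k)$ with $s\alpha$ rational. Then $\xi+s\alpha$ is
big, so Proposition \ref{nef} applies, with $s'=s_\Omega+O(1/k)$. All constants
implied by $O(1/k)$ are absolute.

A divisor contracted by $f$ would be covered by rational curves of
$\alpha$-degree zero \cite{Ka91}. One of them would meet $U$, and $\Omega_X$
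has a negative slope on every rational curve, contrary to Proposition
\ref{nef}. So $f$ is small and $\alpha|_S$ is ample. Every curve in the general
surface $S$ meets $U$, so $\Omega_X|_S\langle s'\alpha\rangle$ and
$T_X|_S\langle2s'\alpha\rangle$ are nef.

Now evaluate \eqref{diag} again, using \eqref{sharp} where it applies. This
subtracts $\int_0^2\int_0^{x/s'}ut^4/24\,dt\,dx$ from the integral, and gives
\[
1\le\frac{32}{s_\Omega^3}-\frac{16u}{5s'^5}.
\]
If $s_\Omega\ge1$, we get $u\le10s_\Omega^2-\frac5{16}s_\Omega^5+O(1/k)$. The
polynomial has its maximum $6\,(64/5)^{2/3}$ at $s_\Omega^3=64/5$. If
$s_\Omega<1$, we use instead $6s'^2-u=(\xi+s'\alpha)^4\alpha\ge0$. This proves
(i) for large $k$.

\smallskip
\emph{Step 2: proof of (ii).} Suppose that $\cE|_S\langle s'\alpha\rangle$ is
nef. Fix $\sigma>s'$ and let $j,l\to\infty$ with $\lambda l/j\to\sigma$. The
surface $S$ is a hyperplane section of $\bar X$ which misses the singular
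points. By the vanishing on $S$, the group $H^2(\bar X,f_*\Sym^j\cE(iH))$ is
independent of $i\ge l$. It is therefore zero, by Serre vanishing. Consequently
\[
h^0(X,\Sym^j\cE(lH))\ge\chi(X,\Sym^j\cE(lH))
+\operatorname{length}R^1f_*\Sym^j\cE ,
\]
and Lemma \ref{local} gives
\begin{equation}\label{lower}
\liminf\frac{120}{j^5}\,h^0(X,\Sym^j\cE(lH))\ge
10\sigma^3-5u\sigma+c_3(\cE)+d_\cE\,n .
\end{equation}
If $s'\ge s_\cE$, then by \eqref{crude}--\eqref{sharp} the left side is at most
$10(\sigma^3-s_\cE^3)-5u(\sigma-s')$. Hence
\begin{equation}\label{key}
c_3(\cE)+d_\cE\,n\le5us'-10s_\cE^3 .
\end{equation}
For $\cE=\Omega_X$ and $s'$ as in Step 1, this is (ii). In particular
$e\ge-256$ when $k$ is large.

For $\cE=T_X$, Step 1 shows that $T_X|_S\langle7\alpha\rangle$ is nef. The
right side of \eqref{lower} is positive for $\sigma=10$, so $s_T\le10$.
Proposition \ref{nef} now applies to $T_X$ with $s'=s_T+O(1/k)$, and
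\eqref{key} gives (ii).
\end{proof}

\section{Euler number zero}

To reach a class which contracts many curves we shall need a positive lower
bound for $u$. When $e\ne0$, Proposition \ref{chern} provides one. The next
result deals with $e=0$.

\begin{propos}\label{flat}
There are absolute constants $u_0,M_1>0$ with the following property. If $e=0$
and $X$ has a normalized ample class $\alpha$ with $\sys(\alpha)\ge M_1$ and
$u\le u_0$, then $b\le129$.
\end{propos}

\begin{proof}
Fix a small $\theta>0$ and a large $k$; both will be absolute constants. We
keep the notation $H=\lambda\alpha$, $S$, $C$. Proposition \ref{chern}(ii)
gives $10s_\Omega^3\le5us_\Omega+\delta$, so $s_\Omega$ is as small as we wish
for suitable $u_0$ and $M_1$. By Proposition \ref{nef} we may assume the
following: $u\le\theta^2$; the slopes of $\Omega_X$ on a curve $R$ meeting $U$
are at most $\theta\,\alpha\cdot R$; and $\Omega_X|_S\langle\theta\alpha\rangle$
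and $T_X|_S\langle\theta\alpha\rangle$ are ample.

If a vector bundle $\cG$ on $X$ has slopes at most $m\,\alpha\cdot C$ on $C$,
with $m\ge1$, then successive restriction to $S$ and $C$ gives
\begin{equation}\label{h0}
h^0(X,\cG)\le\operatorname{rank}\cG\cdot\bigl(m^3/6+O(m^2)\bigr).
\end{equation}
This holds in any characteristic, and the implied constant depends only on
$\lambda$.

\smallskip
\emph{Step 1: after removing finitely many curves and points from $U$, the
Seshadri constant of $\alpha$ is at least $7/8$ at every $x\in U$.}
The class $m(9\alpha\boxtimes\alpha)$ on $X\times X$ has about $9^3m^6/36$
sections. By \eqref{h0}, vanishing to order $tm$ on the diagonal imposes at most
about $(10t)^3m^6/36$ conditions. So there is an effective divisor
$\Theta\equiv9\alpha\boxtimes\alpha$, proportional to an integral one, whose
multiplicity $t$ along the diagonal is at least $8/9$.

Let $Z$ be the blow-up of the diagonal, with exceptional divisor
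$E=\bp(\Omega_X)$, and let $\Theta'$ be the strict transform of $\Theta$. Apply
Proposition \ref{mult} to $t^{-1}\Theta'|_E\equiv\xi+(10/t)\alpha$. If $M_1$ is
large then, after shrinking $U$, the divisor $\Theta'$ has multiplicity less
than $5t/k$ at all points of $E$ over $U$.

Let $R$ be a curve of multiplicity $\mu$ at $x\in U$, and lift the
normalization of $\{x\}\times R$ to $Z$. Since
$\Omega_Z\subset\Omega_{X\times X}(E)$, the slopes of $\Omega_Z$ on the lift are
at most $\theta\,\alpha\cdot R+\mu$. Lemma \ref{leading} gives
\[
\alpha\cdot R-t\mu\ge-(5t/k)(\theta\,\alpha\cdot R+\mu).
\]
For large $k$ this implies $\alpha\cdot R\ge7\mu/8$, as claimed.

Separation of jets is an open condition and passes to multiples. By
\cite[5.1.17]{Laz} and quasi-compactness, there are integers $l_0$ and
$n_0>\frac67\lambda l_0$ such that $l_0H$ separates $n_0$-jets at all points
of $U$.

\smallskip
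\emph{Step 2: reduction modulo $p$.} Spread out these data and specialize to an
algebraically closed field of characteristic $p\gg0$. Ampleness, separation of
jets, and the equalities $h^0(T)=0$ and $h^1(T)=b$ for $T=T_X$ are preserved.
Let $F$ be the absolute Frobenius. Put $L=lH$, where $l$ is the largest
multiple of $l_0$ with $\lambda l\le7p/2$. Then $L$ separates $3p$-jets on $U$.
Hence the bundle $\cF=F_*L$, of rank $r=p^3$, is generated by its global
sections on $U$.

We can therefore choose two maps $\cO^r\to\cF$ whose determinants are nonzero
and have no common component. Their tensor product is a complex
\[
0\to\cO^{r^2}\to\cF^{2r}\to\cF\otimes\cF .
\]
It is exact wherever one of the determinants is invertible, and hence
everywhere, since $X$ is normal. Tensoring with $T$ and taking cohomology gives
\[
r^2b\le h^0(T\otimes\cF\otimes\cF)
-2r\bigl(h^0(T\otimes\cF)-h^1(T\otimes\cF)\bigr).
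\]
In Step 3 we show that $H^2(T\otimes\cF)=H^2(F^*T\otimes L)$ vanishes. Granting
this,
\begin{equation}\label{koszul}
p^6b\le h^0(F^*T\otimes F^*\cF\otimes L)-2p^3\chi(F^*T\otimes L).
\end{equation}
Since $K_X\sim0$, the dual of $F^*\cF$ is $F^*F_*L^{-1}$. Powers of the ideal
of the diagonal filter this bundle by quotients of
$\Sym^j\Omega_X\otimes L^{-1}$ with $j<3p$. Tensor products of ample bundles
are ample \cite{Ba}, so \eqref{h0} applies to $F^*T\otimes F^*\cF\otimes L$
with $m=(7+4\theta)p$. As $e=0$, Riemann--Roch gives
\[
\chi(F^*T\otimes L)=p^3\bigl(\tfrac12(7/2)^3-\tfrac72u\bigr)+O(p^2).
\]
Letting $p\to\infty$ in \eqref{koszul}, we find for small $\theta$ that
\[
b\le\tfrac12(7+4\theta)^3-(7/2)^3+7u=128.625+O(\theta)<130 .
\]

\smallskip
\emph{Step 3: the vanishing.} We use the Mumford--Reider method. By Serre
vanishing it suffices to show that $H^1(S,F^*T\otimes L(iH))=0$ for $i\ge1$.
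Since $K_S=H|_S$, this group is dual to $H^1(S,\cG^*)$, where
$\cG=F^*T\otimes L((i-1)H)|_S$. Put $h=c_1(\cG)/3$, a multiple of $\alpha|_S$
with coefficient at least $3p$. Then
\begin{equation}\label{G}
\cG\langle-(1-\theta)h\rangle\text{ and }\cG^*\langle(1+\theta)h\rangle
\text{ are nef},\qquad c_2(\cG)\le(3+\theta^2)h^2 .
\end{equation}
These properties persist under Frobenius pullback, with $h$ replaced by $ph$.

Suppose that there is a non-split extension $0\to\cO_S\to\cV\to\cG\to0$. We
have $\operatorname{Hom}(F^{a*}\cG,\Omega_S)=0$ for all $a\ge1$, because
$\Omega_S$ embeds in a sum of copies of $\cO(cH)$ with $c$ independent of $p$.
As $F_*\cO_S/\cO_S\subset F_*\Omega_S$, all Frobenius pullbacks of the
extension are non-split. Replacing it by one of them, we may assume that the
Harder--Narasimhan factors of $\cV$ with respect to $h$ are strongly semistable
\cite[Theorem 2.7]{La}. Measure slopes in units of $h^2$. Langer's inequality
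\cite[Theorem 5.1]{La} then says
\[
16\,(\mu_{\max}-\tfrac34)(\tfrac34-\mu_{\min})
\ge\frac{3c_1(\cV)^2-8c_2(\cV)}{h^2}\ge3-8\theta^2 .
\]
Since $\mu_{\max}\le1+\theta$, for small $\theta$ the bundle $\cV$ has a
torsion-free quotient $\cQ$ of slope less than $1/4$.

By \eqref{G}, the map $\cO_S\to\cQ$ is nonzero. If $\cQ$ has rank $q$, then
$\cQ/\cO_S$ is a quotient of $\cG$ and has degree at least $(q-1)(1-\theta)$.
Hence $q=1$, and $\cQ^{**}=\cO_S(D)$ with $D$ effective and $h\cdot D<h^2/4$.
Also $D\ne0$, as the extension does not split. The induced map
$\cG\to\cO_D(D)$ is surjective at the generic points of $D$. So \eqref{G} gives
$D\cdot D_i\ge(1-\theta)h\cdot D_i$ for every component $D_i$, and therefore
$D^2\ge(1-\theta)h\cdot D$. By the Hodge index theorem
$h\cdot D\ge(1-\theta)h^2$, a contradiction.
\end{proof}

\section{Finiteness results}

\begin{propos}\label{sysbound}
For every $\rho$ there is a constant $M$ such that $\sys\le M$ on the big cone
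of every Calabi--Yau threefold with Picard number $\rho$ and large Hodge
numbers.
\end{propos}

\begin{proof}
By (C), $\pi_1(X)$ is finite. Fix a small $\delta$ in Proposition \ref{chern}.
Suppose that, after a change of model, $X$ has a normalized ample class
$\alpha$ with $\sys(\alpha)>M$, where $M$ is large in terms of $\rho$.

We first note that $c_2\cdot\alpha\ge u_1=\min(1,u_0)$. If $e\ne0$, this
follows from $2\le|e|\le20(u/6)^{3/2}+\delta$. If $e=0$, then $b\ge130$ and
Proposition \ref{flat} applies.

Write $\alpha$ as a sum of at most $\rho$ classes on extremal rays of the nef
cone. One of them, say $\beta$, satisfies $c_2\cdot\beta\ge u_1/\rho$. Put
$w=u_1/(34\rho)$. We claim that $\beta^3\ge w^3$. If not, there is
$\tau\in(0,1)$ such that the ample class $\alpha'=(\beta+\tau\alpha)/w$ has
volume one. Then $c_2\cdot\alpha'\ge34$, and $\sys(\alpha')>wM/2$ by
\eqref{compare}. For $M>2M_0/w$, a nearby normalized class contradicts
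Proposition \ref{chern}(i).

Thus $\beta$ is big. By (A), its ray is rational and the curves it contracts
span a hyperplane in $N_1(X)$. By \eqref{compare}, $\sys(\beta)>wM$. So
\eqref{256} applies to the normalization of $\beta$, with $n\ge\rho-1$, and
yields
\[
2b-2\le256,\qquad3\rho-2b-1\le256 .
\]
These inequalities say that the Hodge numbers are not large.
\end{proof}

\begin{theorem}\label{main}
For every $\rho$ there is a constant $\kappa(\rho)$ such that every
Calabi--Yau threefold with Picard number $\rho$ and large Hodge numbers has a
minimal model carrying an ample divisor $L$ with $L^3\le\kappa(\rho)$. Among
these threefolds, only finitely many birational classes have any given period
point.
\end{theorem}

\begin{proof}
Calabi--Yau threefolds with a fibration form a bounded family
\cite[Corollary 1.2]{EFGMS}, so we may assume that $X$ is not fibred. By
Propositions \ref{sysbound} and \ref{KM}, $X$ has a big integral divisor $A$ of
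volume at most $V=V(\rho)$.

We use two results of Birkar \cite[Theorem 1.1 and Corollary 1.6]{Bi} on
projective threefolds with canonical singularities and $K\sim0$. First, there
is an absolute constant $m$ such that $|mN|$ is birational for every nef and
big integral divisor $N$. Second, the threefolds carrying such an $N$ of bounded
volume form a bounded family.

Apply the first result at the end of the $A$-minimal model program. It shows
that the movable part of $|mA|$ is big. This divisor has volume at most $m^3V$,
and by (A) it is nef on a minimal model of $X$. By the second result that model
lies in a bounded family, which gives $\kappa(\rho)$.

Flops preserve the period point. The last assertion now follows from
Szendr\H oi's theorem \cite[Theorem 4.2]{Sz} with $\kappa=\kappa(\rho)$.
\end{proof}

By \cite[Theorem 1.1]{Xu}, the Picard numbers of Calabi--Yau threefolds are
bounded by an absolute constant. Taking the maximum of the corresponding
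$\kappa(\rho)$ gives the Theorem of the Introduction. The following corollaries
do not need \cite{Xu}.

\begin{corollary}
Calabi--Yau threefolds with $h^{1,1}=1$ and $h^{2,1}\ge130$ have bounded degree
and form finitely many deformation families. Up to isomorphism, only finitely
many of them have a given period point.
\end{corollary}

\begin{proof}
A threefold of Picard number one is its only minimal model, so Theorem
\ref{main} bounds the threefolds themselves.
\end{proof}

\begin{corollary}
The Fourier--Mukai partners of a Calabi--Yau threefold with large Hodge numbers
fall into finitely many birational classes.
\end{corollary}

\begin{proof}
The partners are Calabi--Yau threefolds with the same Hodge numbers \cite{PS}
and the same polarized Hodge structure on $H^3(X,\mathbb Z)/\mathrm{torsion}$
\cite[\S2]{OR}. Apply Theorem \ref{main}.
\end{proof}

The movable cone conjecture implies that each birational class contains
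finitely many Calabi--Yau threefolds up to isomorphism. It would therefore
allow us to replace birational classes by isomorphism classes in these
finiteness statements. A proposed proof in dimension three, due to Li, is
mentioned in \cite[\S6]{JS}; we have not used it.

\begin{thebibliography}{99}\small
\bibitem{AH} F. Anella, A. H\"oring, Twisted cotangent bundles of
hyperk\"ahler manifolds, J. \'Ec. polytech. Math. 8 (2021).
\bibitem{Ba} C. Barton, Tensor products of ample vector bundles in
characteristic $p$, Amer. J. Math. 93 (1971).
\bibitem{Be} A. Beauville, Vari\'et\'es k\"ahleriennes dont la premi\`ere
classe de Chern est nulle, J. Differential Geom. 18 (1983).
\bibitem{Bi} C. Birkar, Geometry of polarised varieties, Publ. Math. IH\'ES
137 (2023).
\bibitem{BO} F. Bogomolov, B. De Oliveira, Hyperbolicity of nodal
hypersurfaces, J. reine angew. Math. 596 (2006).
\bibitem{CP} F. Campana, M. P\u aun, Foliations with positive slopes and
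birational stability of orbifold cotangent bundles, Publ. Math. IH\'ES 129
(2019).
\bibitem{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, Local positivity of ample
line bundles, J. Differential Geom. 42 (1995).
\bibitem{EFGMS} P. Engel, S. Filipazzi, F. Greer, M. Mauri, R. Svaldi,
Boundedness of some fibered $K$-trivial varieties, arXiv:2507.00973.
\bibitem{Fl} H. Flenner, Restrictions of semistable bundles on projective
varieties, Comment. Math. Helv. 59 (1984).
\bibitem{FH} O. Fujino, K. Hashizume, Adjunction and inversion of adjunction,
Nagoya Math. J. 249 (2023).
\bibitem{Gr94} M. Gross, A finiteness theorem for elliptic Calabi--Yau
threefolds, Duke Math. J. 74 (1994).
\bibitem{Gr97} M. Gross, Deforming Calabi--Yau threefolds, Math. Ann. 308
(1997).
\bibitem{HPS} C. Hacon, M. Popa, C. Schnell, Algebraic fiber spaces over
abelian varieties: around a recent theorem by Cao and P\u aun, Contemp. Math.
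712 (2018).
\bibitem{Kan} A. Kanazawa, Chern bounds and tangent geometry of polarized
Calabi--Yau threefolds, arXiv:2609.17513.
\bibitem{KW} A. Kanazawa, P. M. H. Wilson, Trilinear forms and Chern classes of
Calabi--Yau threefolds, Osaka J. Math. 51 (2014).
\bibitem{Ka88} Y. Kawamata, Crepant blowing-up of 3-dimensional canonical
singularities and its application to degenerations of surfaces, Ann. of Math.
127 (1988).
\bibitem{Ka91} Y. Kawamata, On the length of an extremal rational curve,
Invent. Math. 105 (1991).
\bibitem{Ka97} Y. Kawamata, On the cone of divisors of Calabi--Yau fiber
spaces, Internat. J. Math. 8 (1997).
\bibitem{KM} D. Kazhdan, G. Margulis, A proof of Selberg's hypothesis, Mat. Sb.
75 (1968).
\bibitem{KMM} S. Keel, K. Matsuki, J. McKernan, Log abundance theorem for
threefolds, Duke Math. J. 75 (1994); corrections, 122 (2004).
\bibitem{Ko} J. Koll\'ar, Flops, Nagoya Math. J. 113 (1989).
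\bibitem{La} A. Langer, Semistable sheaves in positive characteristic, Ann. of
Math. 159 (2004).
\bibitem{Laz} R. Lazarsfeld, Positivity in Algebraic Geometry I, II, Springer,
2004.
\bibitem{Mi} Y. Miyaoka, The Chern classes and Kodaira dimension of a minimal
variety, Adv. Stud. Pure Math. 10 (1987).
\bibitem{Na} M. Nakamaye, Seshadri constants at very general points, Trans.
Amer. Math. Soc. 357 (2005).
\bibitem{OR} J. C. Ottem, J. V. Rennemo, A counterexample to the birational
Torelli problem for Calabi--Yau threefolds, J. London Math. Soc. 97 (2018).
\bibitem{PT} M. P\u aun, S. Takayama, Positivity of twisted relative
pluricanonical bundles and their direct images, J. Algebraic Geom. 27 (2018).
\bibitem{PS} M. Popa, C. Schnell, Derived invariance of the number of
holomorphic 1-forms and vector fields, Ann. Sci. \'ENS 44 (2011).
\bibitem{Re} M. Reid, Canonical 3-folds, Journ\'ees de G\'eom\'etrie
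Alg\'ebrique d'Angers, 1980.
\bibitem{Sz} B. Szendr\H oi, Some finiteness results for Calabi--Yau
threefolds, J. London Math. Soc. 60 (1999); alg-geom/9708011.
\bibitem{Wi} P. M. H. Wilson, Boundedness questions for Calabi--Yau threefolds,
J. Algebraic Geom. 30 (2021).
\bibitem{Xu} K. Xu, Picard ranks and Hodge numbers of Calabi--Yau varieties,
arXiv:2611.30618 (the version with this title).
\bibitem{BCY} Boundedness of Calabi--Yau threefolds I, II, arXiv:2612.42527 and
arXiv:2612.44207.
\bibitem{Jet} Jet estimates and canonical non-vanishing -- a survey,
arXiv:2612.21064.
\bibitem{JS} Report on the first Jane Street Math+AI Workshop,
arXiv:2612.50916.
\bibitem{Ind} Uniform indices and effective Iitaka fibrations,
arXiv:2612.25064.
\end{thebibliography}

\end{document}
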